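\documentclass[11pt,a4paper]{article}
\usepackage{amsfonts,amssymb,amsmath,latexsym}

\newcommand{\rr}{\mathbb{R}}
\newcommand{\zz}{\mathbb{Z}}
\newcommand{\al}{\alpha}
\newcommand{\ep}{\epsilon}
\newcommand{\ii}{\mathrm{i}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\FG}{F_{\mathrm{GUE}}}

\newtheorem{thm}{Theorem}
\newtheorem{lem}[thm]{Lemma}

\title{On the free energy of a directed polymer driven by hyperbolic rotations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We introduce and solve a directed polymer in $1+1$ dimensions which lies outside
the beta-gamma family. We compute its free energy and prove GUE Tracy--Widom
fluctuations, in every direction and for every value of the parameter. The same
is done for a continuous-time polymer on $\zz$ with symmetric nearest-neighbour
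jumps, whose free energy density is $\pi^2/2$ plus four times Catalan's constant.
The solution comes from a new correspondence of Robinson--Schensted--Knuth type,
in which the spherical functions of $GL(k,\rr)$ take the place of Whittaker
functions.
\end{abstract}

\section{Introduction}

Fix $0<\al<1$, and let $\theta_{ij}$, $(i,j)\in\zz^2$, be independent positive
random variables with law
\[
\nu_\al(d\theta)=\frac{(\sinh\theta)^{\al-1}}{c(\al)}\,d\theta,
\qquad
c(z)=\frac{1}{2\sqrt\pi}\,\Gamma\Big(\frac z2\Big)\Gamma\Big(\frac{1-z}2\Big).
\]
We call them \emph{angles}, and place $\theta_{ij}$ at the vertex in row $i$ and
column $j$ of the square lattice. Rows are numbered northwards and columns
eastwards. For $k\le n$ put
\begin{equation}\label{zed}
Z(k,n)=\sum_{\gamma}\ \prod_{\gamma\text{ goes straight at }(i,j)}\sinh\theta_{ij}
\prod_{\gamma\text{ turns at }(i,j)}\cosh\theta_{ij},
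\end{equation}
the sum being over north-east paths which enter $(1,1)$ from the west and leave
$(k,n)$ to the east. (Steeper directions are obtained by reflection in the
diagonal.) Write $\ell=\log c$, so that
$2\ell'(z)=\Psi(\frac z2)-\Psi(\frac{1-z}2)$, where $\Psi$ is the digamma
function. We will show that, for $0<p\le q$,
\begin{equation}\label{fre}
\lim_{N\to\infty}\frac1N\log Z(\lfloor pN\rfloor,\lfloor qN\rfloor)
=\inf_{0<u<1-\al}\big[q\,\ell'(\al+u)-p\,\ell'(u)\big]
\end{equation}
in probability, and that the fluctuations are of order $N^{1/3}$ and have the GUE
Tracy--Widom law in the limit. When $p=q=1$ the right side is
$\Psi(\frac{1+\al}4)-\Psi(\frac{1-\al}4)$.

Letting $\al\to0$ gives a polymer on $\zz$ which can jump in both directions.
Attach to each bond of $\zz$ an independent Poisson process of pairs
$(s,\theta)\in(0,\infty)^2$ with intensity $ds\,d\theta/\sinh\theta$. A path which
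is at an end of the bond just before time $s$ either stays, with weight
$\cosh\theta$, or crosses the bond, with weight $\sinh\theta$. It moves at no other
times. Let $\mathcal Z_t(y)$ be the total weight of the paths, with finitely many
jumps, from $0$ at time $0$ to $y$ at time $t$. We prove a Tracy--Widom limit for
this model at every velocity, and in particular that, almost surely,
\begin{equation}\label{cat}
\lim_{t\to\infty}\frac1t\log\mathcal Z_t(0)
=\frac{\pi^2}{2}+4\sum_{m\ge0}\frac{(-1)^m}{(2m+1)^2}.
\end{equation}

Polymers with an explicit free energy are rare. Moriarty and O'Connell \cite{MO}
computed it for the Brownian model of O'Connell and Yor \cite{OY}, whose paths jump
in one direction only, and pointed out that no such formula was available for the
classical lattice polymer. Four solvable lattice polymers have since become
standard: the log-gamma \cite{S}, strict-weak \cite{CSS,OO}, beta \cite{BaC} and
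inverse-beta \cite{TL} models. Chaumont and Noack \cite{CN} characterised these
four by a stationarity property, within a class of models with weights on edges.
Tracy--Widom limits are proved in \cite{BC,BCF} for the Brownian model, in
\cite{BCR,BCD,OO,BaC} for lattice models, and in \cite{ACQ} for the continuum
polymer. Exact laws for the Brownian and log-gamma models come from the geometric
Robinson--Schensted--Knuth (RSK) correspondence and Whittaker functions
\cite{O,COSZ,OSZ}.

The model \eqref{zed} is not in the class considered in \cite{CN}: each vertex acts
on its two incoming edges by an invertible matrix, a hyperbolic rotation, rather
than by a matrix of rank one. The usual geometric RSK correspondence, which is
built from minors, is replaced here by a bijection built from eigenvalues. Its
output is described by the Heckman--Opdam functions of multiplicity $1/2$, in the
integral form found by Halln\"as and Ruijsenaars \cite{HR}. Measures defined by
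Heckman--Opdam functions are known in random matrix theory \cite{BG}. To our
knowledge they have not been realised by a polymer before, and \eqref{cat} is the
first explicit non-zero free energy density for a disordered polymer with symmetric
nearest-neighbour jumps on $\zz$ in continuous time. The results depend on the
special law $\nu_\al$; we do not compute the free energy for general weights.

Several ideas are borrowed. The rotations are those of the Ising star-triangle
transformation (see \cite{KKS}). The law $\nu_\al$ is the hyperbolic form of the
densities in Hurwitz's parametrisation of the orthogonal group, and a beta-type
average of such rotations is used in \cite{CDI} to study the spinorial $R$-matrix.
We construct the bijection one vertex at a time, as in \cite{F,OSZ}. The passage
from a Cauchy identity to a multiple integral follows \cite{O,COSZ}, and the passage
from there to a Fredholm determinant follows \cite{BCR}.

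Section \ref{burke} gives a Burke property which suggests \eqref{fre}, and states
the theorems for the lattice model. They are proved in section \ref{proofs}. The
continuous-time model is treated in section \ref{cts}, and section \ref{rmt}
records two consequences for matrices.

\section{A Burke property and its matrix version}
\label{burke}

Let $\xi_{ij}$ and $\eta_{ij}$ be partition functions attached to the edges which
leave $(i,j)$ to the east and to the north, respectively. For any boundary data they
satisfy
\begin{equation}\label{rec}
\begin{aligned}
\xi_{ij}&=\xi_{i,j-1}\sinh\theta_{ij}+\eta_{i-1,j}\cosh\theta_{ij},\\
\eta_{ij}&=\xi_{i,j-1}\cosh\theta_{ij}+\eta_{i-1,j}\sinh\theta_{ij}.
\end{aligned}
\end{equation}
A hyperbolic rotation preserves a difference of squares. We can therefore look for
solutions in which each face of the lattice carries a positive number, and the
square of the value on an edge is the sum of the numbers on the two adjacent faces.
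Suppose the faces to the south-west, north-west, south-east and north-east of a
vertex with angle $\theta$ carry $H_0,H_-,H_+$ and $H_1$. Then \eqref{rec} reads
\[
\sqrt{H_1+H_-}=\sqrt{H_0+H_-}\,\cosh\theta+\sqrt{H_0+H_+}\,\sinh\theta .
\]
Define the inputs and outputs of the vertex by
\[
U=\sqrt{H_+/H_0},\quad V=\sqrt{H_0/H_-},\qquad
U'=\sqrt{H_1/H_-},\quad V'=\sqrt{H_+/H_1}.
\]
Let $\lambda_\al(ds)=c(\al)^{-1}s^{\al-1}(1+s^2)^{-1/2}ds$ be the law of
$\sinh\theta$ under $\nu_\al$. The following is the analogue of the output theorem
for generalised Brownian queues \cite{OY}.

\begin{thm}\label{tburke}
Let $0<u<1-\al$. If $(U,V,\theta)$ has law
$\lambda_{\al+u}\otimes\lambda_u\otimes\nu_\al$, then $(U',V')$ has law
$\lambda_{\al+u}\otimes\lambda_u$.
\end{thm}
\textbf{Proof.} Since $UV=U'V'$, we may condition on this product and regard
$H_\pm$ as constants. Parametrise $(0,\infty)$ by
\[
H(\tau)=(\sqrt{H_-}\cosh\tau+\sqrt{H_+}\sinh\tau)^2-H_-
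=(A+B\coth\tau)\sinh^2\tau,\qquad\tau>0,
\]
where $A=H_-+H_+$ and $B=2\sqrt{H_-H_+}$. The vertex adds $\theta$ to $\tau$, and
$dH/d\tau=2\sqrt{(H+H_-)(H+H_+)}$. Hence the conditional density of $\tau$ is
proportional to $H^{-(1+\al)/2}$, and we must show that the conditional density of
$\tau+\theta$ is proportional to $H^{-(1-\al)/2}$. The substitution $p=\coth\tau'$
gives
\begin{multline*}
\int_0^\tau H(\tau')^{-\frac{1+\al}2}\sinh^{\al-1}(\tau-\tau')\,d\tau'\\
=\sinh^{\al-1}\tau\int_{\coth\tau}^\infty(A+Bp)^{-\frac{1+\al}2}(p-\coth\tau)^{\al-1}dp,
\end{multline*}
and this beta integral is a constant multiple of $H(\tau)^{-(1-\al)/2}$.
\hfill$\Box$

\medskip
Theorem \ref{tburke} provides, for each $u$, a solution of \eqref{rec} with
stationary ratios. The mean increase of its logarithm across $k$ rows and $n$
columns is $n\ell'(\al+u)-k\ell'(u)$. Such a solution is a superposition of
point-to-point partition functions. Reasoning as in \cite{OY,MO}, one expects this
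quantity to bound the free energy from above, with equality for the best $u$, and
this leads to \eqref{fre}.

To prove the formula and find the fluctuations, we use matrices in place of the
numbers $H$. From now on $\xi_{ij},\eta_{ij}\in\rr^k$ denote the solution of
\eqref{rec} on the $k\times n$ rectangle for which $\eta_{0j}=0$ and $\xi_{i0}$ is
the $i$th basis vector. The $l$th coordinate thus counts paths which enter along
row $l$. Set
\begin{equation}\label{defH}
H(i,j)=\sum_{l=1}^i(-1)^{i-l}\xi_{lj}\xi_{lj}^T,\qquad
J=\operatorname{diag}(1,-1,1,\ldots).
\end{equation}
Let $W_m=\{x\in\rr^m:x_1>\cdots>x_m>0\}$. For $x\in W_m$ and $y\in W_{m'}$ write
\[
|x|=\prod_a x_a,\qquad \Delta(x)=\prod_{a<b}(x_a^2-x_b^2),\qquad
K(x,y)=\prod_{a,b}(x_a^2+y_b^2)^{-1/2},
\]
with empty products equal to $1$, and let $\mu_m(dx)=\Delta(x)|x|^{-m}dx$. For
$x\in W_k$, $a\in\rr^k$ and $b\in\rr^n$ define
\begin{align*}
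\Phi_a(x)&=|x|^{\frac{k-1}2}\int\prod_{i=1}^k
\Big(\frac{|x^i|}{|x^{i-1}|}\Big)^{a_i}K(x^{i-1},x^i)\prod_{i<k}\Delta(x^i)\,dx^i,\\
\Xi_b(x)&=|x|^{\frac{k-1}2}\int K(y^k,1)\prod_{j=1}^n
\Big(\frac{|y^j|}{|y^{j-1}|}\Big)^{b_j}K(y^{j-1},y^j)\prod_{j<n}\Delta(y^j)\,dy^j,
\end{align*}
where $x^i\in W_i$, $y^j\in W_{j\wedge k}$ and $x^k=y^n=x$. Note that
$\Xi_b(x)=\Phi_b(x)K(x,1)$ when $n=k$.

\begin{thm}\label{tlaw}
Let $k\le n$. For all positive angles, the eigenvalues of $JH(k,n)$ are
$x_1^2,\ldots,x_k^2$ for some $x\in W_k$. If the $\theta_{ij}$ are independent with
laws $\nu_{a_i+b_j}$, where $0<a_i+b_j<1$, then $x$ has law
\[
\prod_{i,j}c(a_i+b_j)^{-1}\,\Phi_a(x)\,\Xi_b(x)\,\mu_k(dx).
\]
\end{thm}

\begin{thm}\label{tdet}
Let $k\le n$, and let the angles be independent with law $\nu_\al$. For $\zeta>0$
and $0<\delta<\min(\al,1-\al)$,
\[
E\prod_{a=1}^k(1+\zeta^2x_a^2)^{-1/2}=\det(I+L).
\]
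Here $L$ acts on the positively oriented circle $|z|=\delta/2$, with measure
$dz/2\pi\ii$, and has kernel
\[
L(z,z')=\frac1{2\pi\ii}\int_{\delta+\ii\rr}\frac{\pi}{\sin\pi(z-w)}\,
\frac{G(w)}{G(z)}\,\frac{dw}{w-z'},\qquad G(w)=\zeta^w\frac{c(\al+w)^n}{c(w)^k}.
\]
\end{thm}

We state the limit theorem in a form which allows $\al\to0$. Put $t=\al k$ and
$v=(n-k)/t$. Then $n\ell(\al+z)-k\ell(z)=tF(z)$, where
\[
F(z)=\frac{\ell(\al+z)-\ell(z)}{\al}+v\,\ell(\al+z).
\]
For $\al=0$ we take $F=\ell'+v\ell$. We have
\begin{equation}\label{poles}
\ell''(z)=\sum_{p\in\mathcal P}(z-p)^{-2},\qquad
\mathcal P=\{0,-2,-4,\ldots\}\cup\{1,3,5,\ldots\},
\end{equation}
so $(\log\ell'')''>0$ on $(0,1)$ and $\ell''$ tends to infinity at both ends. It
follows that $F''$ has exactly one zero $u$ in $(0,1-\al)$, that $F''<0$ on
$(0,u)$, and that $F'''(u)>0$. Define
\[
f(\al,v)=F'(u)=\min_{(0,1-\al)}F',\qquad \chi(\al,v)=(F'''(u)/2)^{1/3}.
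\]
The functions $u,f,\chi$ are smooth on $[0,1)\times[0,\infty)$. Our main result,
which contains \eqref{fre}, is the following.

\begin{thm}\label{tmain}
Let $\al\in(0,1)$ and $k\le n$ vary along a sequence for which $t\to\infty$ and
$(\al,v)$ converges to a point of $[0,1)\times[0,\infty)$. Then, for every
$r\in\rr$,
\[
P\left(\frac{\log Z(k,n)-tf(\al,v)}{\chi(\al,v)\,t^{1/3}}\le r\right)\to\FG(r),
\]
where $\FG$ is the GUE Tracy--Widom distribution function.
\end{thm}

\section{Proofs}
\label{proofs}

By \eqref{rec},
$\xi_{ij}\xi_{ij}^T+\xi_{i,j-1}\xi_{i,j-1}^T
=\eta_{ij}\eta_{ij}^T+\eta_{i-1,j}\eta_{i-1,j}^T$. Together with \eqref{defH} this
gives
\begin{equation}\label{faces}
H(i,j)+H(i-1,j)=\xi_{ij}\xi_{ij}^T,\qquad H(i,j)+H(i,j-1)=\eta_{ij}\eta_{ij}^T .
\end{equation}
The matrix $H(i,j)$ vanishes outside its leading $i\times i$ block. On that block
$H(i,0)=(-1)^{i-1}J$, and $H(i,j)-(-1)^jH(i,0)$ has rank at most $j$. So, for all
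real angles,
\begin{equation}\label{triv}
\det(z-JH(i,j))=z^{k-i}\big(z+(-1)^{i+j}\big)^{(i-j)_+}\,q_{ij}(z),
\end{equation}
where $q_{ij}$ is a monic polynomial of degree $i\wedge j$. Its coefficients are
smooth functions of the angles in $[1,i]\times[1,j]$. The vectors
$\xi_{1j},\ldots,\xi_{ij}$ form a triangular matrix, whose diagonal entries are the
weights of straight paths. Hence
\begin{equation}\label{const}
q_{ij}(0)=\pm\prod_{i'\le i,\,j'\le j}\sinh^2\theta_{i'j'} .
\end{equation}

\begin{lem}\label{lflow}
Suppose that all angles are positive, let $i,j\ge1$, and put $m=i\wedge j$.
\begin{enumerate}
\item The roots of $q_{ij}$ are the squares of the coordinates of a point
$x(i,j)\in W_m$, and $|x(i,j)|=\prod_{i'\le i,\,j'\le j}\sinh\theta_{i'j'}$.
\item Let $y=x(i,j-1)$, $y'=x(i-1,j)$ and
$\rho(s)=K(s,y)K(s,y')K(s,1)^{\one_{i=j}}$. As a function of $\theta=\theta_{ij}$,
the point $x=x(i,j)$ starts from $(x(i-1,j-1),0)$ at $\theta=0$ and satisfies
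\begin{equation}\label{flow}
\rho(x_a)\frac{dx_a}{d\theta}=\prod_{b\ne a}|x_a^2-x_b^2|^{-1},\qquad 1\le a\le m.
\end{equation}
\item The sums $T(i,j)=\sum_ax_a(i,j)^2$ satisfy
\begin{equation}\label{grow}
T(i,j)\ge T(i-1,j-1)+T(i-1,j)\sinh^2\theta_{ij}.
\end{equation}
\end{enumerate}
\end{lem}
\textbf{Proof.} We use induction on $i+j$, the points $x(i,0)$ and $x(0,j)$ being
empty. Write $H,\xi,\eta$ for $H(i,j),\xi_{ij},\eta_{ij}$, and let
\[
P=\det(z-JH),\qquad
\begin{pmatrix}g_1&g\\ g&g_2\end{pmatrix}=-(\eta\ \ \xi)^T(zJ-H)^{-1}(\eta\ \ \xi).
\]
By \eqref{faces},
\[
\det(z+JH(i,j-1))=P(1-g_1),\qquad \det(z+JH(i-1,j))=P(1-g_2).
\]
Adding $\tau$ to $\theta$ leaves these two determinants unchanged. It replaces
$\eta$ by $\eta\cosh\tau+\xi\sinh\tau$, and so adds
$(\xi\xi^T+\eta\eta^T)\sinh^2\tau+(\xi\eta^T+\eta\xi^T)\sinh\tau\cosh\tau$ to $H$.
A $2\times2$ determinant shows that $P$ is multiplied by
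\[
(\cosh\tau+g\sinh\tau)^2-(1-g_1)(1-g_2)\sinh^2\tau .
\]
In particular $2gP=\dot P$, where the dot denotes $\partial/\partial\theta$. Write
$q_\theta$ for $q_{ij}$. On multiplying by $P^2$ and cancelling the trivial factors
in \eqref{triv}, we obtain the polynomial identity
\begin{equation}\label{key}
q_{\theta+\tau}\,q_\theta=\big(q_\theta\cosh\tau+\tfrac12\dot q_\theta\sinh\tau\big)^2
-zQ(z)\sinh^2\tau,
\end{equation}
where
\[
Q(z)=(z+1)^{\one_{i=j}}\prod_b(z+y_b^2)\prod_b(z+{y_b'}^2).
\]
By induction $Q>0$ on $[0,\infty)$. It follows from \eqref{key} that
\begin{equation}\label{atroot}
\dot q_\theta(z)^2=4zQ(z)\qquad\text{whenever }q_\theta(z)=0.
\end{equation}
So a simple positive root of $q_\theta$ has non-zero velocity
$-\dot q_\theta/q_\theta'$.

At $\theta=0$ we have $H(i,j)=H(i-1,j-1)$, so $q_0=zq_{i-1,j-1}$ has simple roots
$z_1>\cdots>z_{m-1}>z_m=0$. For small $\theta>0$ the roots are still real and
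simple. The smallest is non-negative by \eqref{atroot} and non-zero by
\eqref{const}. It is therefore positive, and so is its velocity.

To find the sign of $\dot z_a$ at $\theta=0$ for $a<m$, multiply $\theta_{i,j-1}$
and $\theta_{i-1,j}$ by $\ep\in[0,1]$. This does not change $q_0$. The initial
velocity of $z_a$ is continuous in $\ep$, and is non-zero for $\ep>0$ by
\eqref{atroot}. When $\ep=0$, the vertex $(i,j)$ acts directly on the two outputs of
$(i-1,j-1)$, and $H(i,j)$ is the matrix $H(i-1,j-1)$ with $\theta$ added to
$\theta_{i-1,j-1}$. In that case the velocity is positive by induction. Hence it is
positive for $\ep=1$.

All the roots thus increase for as long as they remain distinct. During this time
the numbers $\dot q_\theta(z_a)=-\dot z_aq'_\theta(z_a)$ alternate in sign. At a
first collision $\dot q_\theta$ would therefore vanish at a positive root of
$q_\theta$, contrary to \eqref{atroot}. With \eqref{const} this proves the first
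part. Taking the square root in \eqref{atroot} gives \eqref{flow}.

For the third part, take $\theta=0$ and $\tau=\theta_{ij}$ in \eqref{key}, and
compare coefficients of $z^{2m-1}$:
\begin{multline*}
T(i,j)=T(i-1,j-1)\cosh2\tau+\dot T|_{\theta=0}\,\sinh\tau\cosh\tau\\
+\big(T(i,j-1)+T(i-1,j)+\one_{i=j}\big)\sinh^2\tau .
\end{multline*}
Every term on the right is non-negative.
\hfill$\Box$

\medskip
The next lemma is the correspondence of RSK type. Consider a sequence of index pairs
$(i_r,j_r)$, $0\le r\le k+n$, going from $(k,0)$ to $(0,n)$, in which each step
lowers $i$ by one or raises $j$ by one. It bounds the Young diagram
$D=\bigcup_r[1,i_r]\times[1,j_r]$, and $i_r=j_r$ exactly when $r=k$. Put
$x^r=x(i_r,j_r)$.

\begin{lem}\label{lrsk}
The map $(\theta_{ij})_{(i,j)\in D}\mapsto(x^r)_r$ is a diffeomorphism from
$(0,\infty)^D$ onto $\prod_rW_{i_r\wedge j_r}$, under which
\begin{equation}\label{jac}
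\prod_{(i,j)\in D}d\theta_{ij}
=K(x^k,1)\prod_{r\ge1}K(x^{r-1},x^r)\prod_r\Delta(x^r)\,dx^r .
\end{equation}
\end{lem}
\textbf{Proof.} We add the vertices of $D$ one at a time. Adding $(i,j)$ replaces
$x^\circ=x(i-1,j-1)$ by $x=x(i,j)$, and leaves the other points, including $y$ and
$y'$, unchanged. By induction every triple $(x^\circ,y,y')$ comes from positive
angles. So, by Lemma \ref{lflow}, the solution of \eqref{flow} from $(x^\circ,0)$
lies in $W_m$ for all $\theta>0$. It suffices to prove that, for fixed $y$ and $y'$,
the map $(x^\circ,\theta)\mapsto x$ is a bijection from $W_{m-1}\times(0,\infty)$ to
$W_m$, and that
\begin{equation}\label{locjac}
\Delta(x)\prod_{a\le m}\rho(x_a)\,dx
=\Delta(x^\circ)\prod_{a<m}\rho(x^\circ_a)\,dx^\circ\,d\theta .
\end{equation}
The vector field in \eqref{flow} extends smoothly across $W_{m-1}\times\{0\}$, and
$x_m$ is strictly increasing along it. Hence the map is smooth and injective.

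For $x$ in the closure of $W_m$, let $E(x)=[x_2,x_1]\cup[x_4,x_3]\cup\cdots$, where
$x_{m+1}=0$, and set
\[
I_p(x)=\int_{E(x)}s^{2p}\rho(s)\,ds,\qquad 0\le p\le m-1.
\]
Along \eqref{flow}, by Lagrange interpolation,
\begin{equation}\label{mom}
\frac{dI_p}{d\theta}=\sum_a\frac{x_a^{2p}}{\prod_{b\ne a}(x_a^2-x_b^2)}=\one_{p=m-1}.
\end{equation}
Thus $I_p(x)=I_p(x^\circ,0)+\theta\one_{p=m-1}$. Computing $dI_0\cdots dI_{m-1}$
from each side by a Vandermonde determinant gives \eqref{locjac}.

For surjectivity, run \eqref{flow} backwards from any $x\in W_m$. The coordinates
decrease, and the non-negative quantity $I_{m-1}$ decreases at unit rate. So the
solution converges in finite time to a boundary point $x^*$ of $W_m$. Suppose that
$x^*\notin W_{m-1}\times\{0\}$. Then two coordinates of $x^*$ coincide, and the
indicator of $E(x^*)$ has at most $m-2$ jumps in $(0,\infty)$, if we ignore null
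sets. As in the Markov moment problem \cite{KN}, choose a polynomial $R$ of degree
at most $m-2$ such that, almost everywhere on $(0,\infty)$, $R(s^2)$ is positive on
$E(x^*)$ and negative off it. By \eqref{mom},
\[
\int_0^\infty(\one_{E(x^*)}-\one_{E(x)})(s)\,R(s^2)\rho(s)\,ds=0.
\]
The integrand is non-negative, so $E(x)=E(x^*)$ up to a null set. This is
impossible, because the indicator of $E(x)$ has $m$ jumps.
\hfill$\Box$

\medskip\noindent
\textbf{Proof of Theorem \ref{tlaw}.} For $(i,j)=(k,n)$ there are no trivial factors
in \eqref{triv}, so the first assertion is part of Lemma \ref{lflow}. By the same
lemma,
\begin{equation}\label{type}
\prod_{i,j}(\sinh\theta_{ij})^{a_i+b_j-1}=\frac1{|x(k,n)|}
\prod_{i=1}^k\Big(\frac{|x(i,n)|}{|x(i-1,n)|}\Big)^{a_i}
\prod_{j=1}^n\Big(\frac{|x(k,j)|}{|x(k,j-1)|}\Big)^{b_j}.
\end{equation}
Multiply this by \eqref{jac} for the full rectangle, and integrate out every point
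except $x(k,n)$.
\hfill$\Box$

\medskip
We now need some harmonic analysis on the cone of real positive definite
$k\times k$ matrices; see \cite[Chapters VII and XIV]{FK} and
\cite[Chapter IV]{He}. The letter $C$ will denote non-zero constants depending only
on $k$. We identify a function of $x\in W_k$ with the $O(k)$-invariant function of a
matrix $X$ with eigenvalues $x_a^2$. The invariant measure $(\det X)^{-(k+1)/2}dX$
then becomes $C\mu_k$. If $D_i$ denotes the $i$th leading principal minor, the
spherical functions are
\[
\varphi_w(X)=\int_{O(k)}\prod_{i=1}^k
\Big(\frac{D_i(OXO^T)}{D_{i-1}(OXO^T)}\Big)^{\frac{w_i}2+\frac{2i-k-1}4}dO,
\qquad w\in\mathbb C^k .
\]
They are symmetric in $w$, homogeneous of degree $\sum w_i$ in $x$, and satisfy
$|\varphi_w|\le\varphi_{\re w}$. For a scalar $s$ we have
$|x|^s\varphi_w=\varphi_{w+s}$, where $s$ is added to every coordinate. We use two
classical results. Gindikin's formula states that, if $\re w_i>(k-1)/2$ for all $i$
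and $B$ is positive definite,
\begin{equation}\label{gind}
\int e^{-\tr XB}\varphi_w(X)\frac{dX}{(\det X)^{(k+1)/2}}
=C\prod_i\Gamma\Big(\frac{w_i}2-\frac{k-1}4\Big)\,\varphi_{-w}(B).
\end{equation}
The Plancherel theorem states that $\hat g(w)=\int g\varphi_w\,d\mu_k$ extends to an
isometry from $L^2(\mu_k)$ onto the symmetric functions on $(\ii\rr)^k$ which are
square integrable for the weight
\begin{equation}\label{planch}
C\prod_{i<l}\big|(w_i-w_l)\tan\tfrac\pi2(w_i-w_l)\big|,
\end{equation}
and that the corresponding inversion formula holds for smooth invariant functions
of compact support. Suppose that $g\ge0$, that $\int g\varphi_0\,d\mu_k<\infty$, and
that the integral $\hat g$ is square integrable for \eqref{planch}. Then
$g\in L^2(\mu_k)$ and $\hat g$ is its transform. Indeed, by inversion and Fubini's
theorem, $g$ and the inverse transform of $\hat g$ have the same integral against
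every test function.

The following identification is established in \cite{HR} for multiplicities larger
than one. For multiplicity $1/2$ there is a short direct proof.

\begin{lem}\label{lsph}
If $a\in\rr^k$ and $|a_i-a_l|<1$ for all $i,l$, then
\[
\Phi_a=C\,\varphi_a\prod_{i<l}\frac1{\cos\frac\pi2(a_i-a_l)} .
\]
\end{lem}
\textbf{Proof.} The case $k=1$ is clear. Let $m=k-1$ and $a'=(a_1,\ldots,a_m)$.
Adding a scalar $s$ to $a$ multiplies both sides by $|x|^s$, so we may assume that
$a_k=0$. Then
\[
\Phi_a(x)=|x|^{m/2}\int K(x,y)\,|y|^{k/2}\,\Phi_{a'}(y)\,\mu_m(dy).
\]
By induction we need only evaluate this with $\varphi_{a'}$ in place of $\Phi_{a'}$.
All integrands below are positive. Write
\[
K(x,y)=C\int_{\rr^{m\times k}}\exp(-\tr YAA^T-\tr AXA^T)\,dA .
\]
By \eqref{gind} in dimension $m$, the integral over $Y$ gives
$C\prod_i\Gamma(\frac{1+a_i}2)\,\varphi_{-a'-k/2}(AA^T)$. Next put $A=B^{1/2}U$,
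where $U$ has orthonormal rows. Then $dA$ is $C(\det B)^{k/2}$ times the product of
the invariant measures in $B$ and $U$. By \eqref{gind} again, the integral over $B$
gives $C\prod_i\Gamma(\frac{1-a_i}2)\,\varphi_{a'-k/2}(UXU^T)$. Finally, the
definition of the spherical functions shows that
\[
(\det X)^{m/4}\int\varphi_{a'-k/2}(UXU^T)\,dU=\varphi_{(a',0)}(X),
\]
and $\Gamma(\frac{1+a_i}2)\Gamma(\frac{1-a_i}2)=\pi/\cos\frac{\pi a_i}2$.
\hfill$\Box$

\medskip
The function $c$ has no zeros, has simple poles on $\mathcal P$, and has residue $1$
at $0$. The reflection formula and Stirling's formula give
\begin{equation}\label{cfacts}
c(z)c(-z)=-\frac{\pi}{z\sin\pi z},\qquad
|c(x+\ii y)|\sim\sqrt{2\pi}\,|y|^{-1/2}e^{-\pi|y|/2},
\end{equation}
the latter as $|y|\to\infty$, uniformly for bounded real $x$.

\medskip\noindent
\textbf{Proof of Theorem \ref{tdet}.} We first take $b_j=\al$ and distinct
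$a_i\in(-\delta/2,\delta/2)$ in Theorem \ref{tlaw}. Write
$\Pi(w)=\prod_{i<l}\cos\frac\pi2(w_i-w_l)$. The law in that theorem has total mass
one for every admissible choice of the row parameters. By Lemma \ref{lsph} and
analytic continuation,
\[
\widehat{\Xi_b}(w)=C\,\Pi(w)\prod_ic(\al+w_i)^n,\qquad -\al<\re w_i<1-\al .
\]
Let $g(x)=\Phi_a(x)\prod_i(1+\zeta^2x_i^2)^{-1/2}$. The same argument for a square
with column parameters $a$, followed by scaling in $x$, gives
\[
\hat g(-w)=C\,\Pi(w)\prod_i\zeta^{w_i-a_i}\prod_{i,l}c(a_l-w_i),
\qquad 0<a_l-\re w_i<1 .
\]
The product of $\Pi^2$ and \eqref{planch} is a multiple of
$\prod_{i<l}(w_i-w_l)\sin\pi(w_i-w_l)$, which is at most a polynomial times
$\prod_ie^{\pi(k-1)|\im w_i|}$. By \eqref{cfacts}, and because $n\ge k$, both
transforms are square integrable on $(-\delta+\ii\rr)^k$. We may therefore apply the
Plancherel theorem to $|x|^{-\delta}\Xi_b$ and $|x|^\delta g$. The required
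expectation equals
\[
C\int_{(-\delta+\ii\rr)^k}\prod_{i<l}(w_i-w_l)\sin\pi(w_i-w_l)
\prod_{i,l}c(a_l-w_i)\prod_i\frac{\zeta^{w_i}c(\al+w_i)^n}{\zeta^{a_i}c(\al+a_i)^n}\,dw .
\]
Put $G_a(w)=\zeta^wc(\al+w)^n/\prod_lc(w-a_l)$. In the strip $|\re w|\le\delta$ this
function is bounded and holomorphic, with simple zeros at the $a_l$. By
\eqref{cfacts} and the rational and trigonometric Cauchy determinants, the integrand
is
\[
C\det\Big[\frac{\pi}{\sin\pi(a_l-w_i)}\Big]\det\Big[\frac1{w_i-a_l}\Big]
\prod_i\frac{G_a(w_i)}{G_a'(a_i)} .
\]
By Andr\'eief's identity the expectation is
\[
C\det\left[\frac1{2\pi\ii}\int_{-\delta+\ii\rr}\frac{\pi}{\sin\pi(a_i-w)}\,
\frac{G_a(w)}{G_a'(a_i)}\,\frac{dw}{w-a_l}\right]_{i,l=1}^k .
\]
Move the contour to $\delta+\ii\rr$. A pole is crossed only when $i=l$, and its
residue is $-1$. So the matrix is the identity plus the matrix of integrals over
$\delta+\ii\rr$. As $\zeta\to0$ these integrals tend to $0$ and the expectation
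tends to $1$, which shows that $C=1$. Evaluating each term of the Fredholm series by
residues at the $a_i$ identifies the determinant with $\det(I+L)$, where $G_a$
replaces $G$. Both sides are continuous in $a$, and we let $a\to0$.
\hfill$\Box$

\medskip
For the asymptotics we need two inequalities. Here and in the next lemma $x$ and $y$
are real numbers. For $y>0$ let
\[
\omega(x,y)=\im\ell'(x+\ii y)=\sum_{p\in\mathcal P}\frac{y}{(x-p)^2+y^2}
=-\frac{\partial}{\partial y}\log|c(x+\ii y)| .
\]

\begin{lem}\label{lineq}
Fix $y>0$.
\begin{enumerate}
\item The function $\omega(x,y)$ is non-decreasing in $x\in[-1,0]$.
\item For $0<x<1$, the ratio $\omega(x,y)/\ell''(x)$ is a non-increasing function of
$|x-\frac12|$.
\end{enumerate}
\end{lem}
\textbf{Proof.} The function $\partial_x\omega=\im\ell''$ is harmonic in the
half-strip $-1<x<0$, $y>0$. By \eqref{poles} it vanishes on $[-1,0)$ and at infinity,
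and has non-negative lower limit at $0$. On the sides $x=0$ and $x=-1$ it equals
\[
-\frac{\partial}{\partial y}\sum_{m\ge0}\frac{(-1)^m(d+m)}{(d+m)^2+y^2}
=-\frac14\,\frac{\partial}{\partial y}\int_\rr e^{\ii ys}\,
\frac{e^{-(d-1/2)|s|}}{\cosh(s/2)}\,ds,
\]
with $d=1$ and $d=2$ respectively. The last integral is a positive multiple of the
convolution of a Cauchy density with $1/\cosh\pi y$. Both factors are even and
decreasing on $(0,\infty)$, and hence so is the convolution. The first part now
follows from the minimum principle.

For the second part put $\ep=(x-\frac12)^2$, $d_m=\frac12+2m$ and
$X_m=d_m^2+y^2+\ep$. Pairing the poles $-2m$ and $1+2m$ gives
\[
\frac{\omega(x,y)}y=\sum_{m\ge0}g_m(y),\qquad \ell''(x)=\sum_{m\ge0}g_m(0),\qquad
g_m(y)=\frac{2X_m}{X_m^2-4d_m^2\ep}.
\]
The logarithmic derivatives $r_m(y)=\partial_\ep\log g_m(y)$ satisfy
\[
r_m(y)=\frac1{X_m}+\frac{4d_m^2-2X_m}{X_m^2-4d_m^2\ep}
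\le r_m(0)=\frac1{d_m^2+\ep}+\frac2{d_m^2-\ep},
\]
and $r_m(0)$ decreases with $m$. The ratio $g_m(y)/g_m(0)$ increases with $m$, being
a weighted mean of the values of $s^2/(s^2+y^2)$ at $s=d_m\pm\sqrt\ep$. Therefore
\[
\frac{\sum g_m(y)r_m(y)}{\sum g_m(y)}\le\frac{\sum g_m(y)r_m(0)}{\sum g_m(y)}
\le\frac{\sum g_m(0)r_m(0)}{\sum g_m(0)},
\]
which says that $\partial_\ep\log(\omega/\ell'')\le0$.
\hfill$\Box$

\medskip
Let $h(z)=F(z)-F(u)-F'(u)(z-u)$. The real part of $h$ is single-valued, and
$h(z)\sim\chi^3(z-u)^3/3$ near $u$. Since $\re\ell'(z)\to0$ as $\im z\to\infty$ in a
vertical strip, we have there
\begin{equation}\label{inf}
\re h(z)=v\log|c(\al+z)|-F(u)-F'(u)(\re z-u)+o(1),
\end{equation}
uniformly for $(\al,v)$ in compact subsets of $[0,1)\times[0,\infty)$.

\begin{lem}\label{lcont}
Let $\al\in[0,1)$, $v\ge0$ and $x_0\in(u-1,-\al)$.
\begin{enumerate}
\item There is a closed piecewise smooth contour $\mathcal C$ in the strip
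$x_0\le\re z\le u$ which avoids $0$ and $-\al$, winds once around $0$, coincides near
$u$ with the rays from $u$ at angles $\pm2\pi/3$, and has $\re h>0$ except at $u$.
\item Let $\mathcal D$ consist of the segments from $u$ to
$u+2\delta e^{\pm\ii\pi/3}$, continued vertically to infinity. For all small
$\delta>0$ we have $\re h<0$ on $\mathcal D\setminus\{u\}$.
\end{enumerate}
\end{lem}
\textbf{Proof.} We first note that $\re h(x+\ii y)$ is non-increasing in $y>0$ when
$x=x_0$ and when $x=u$. By continuity it is enough to treat $\al>0$, when
\[
-\al\,\partial_y\re h(x+\ii y)=(1+\al v)\,\omega(\al+x,y)-\omega(x,y).
\]
For $x=x_0$ this is non-negative by the first part of Lemma \ref{lineq}. For $x=u$
we have $1+\al v=\ell''(u)/\ell''(\al+u)\ge1$, so $\al+u$ is at least as close to
$\frac12$ as $u$ is, and the second part of that lemma applies.

In the half-strip $x_0<x<u$, $y>0$, let $\Omega$ be the component of $\{\re h>0\}$
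which contains an initial piece of the ray from $u$ at angle $2\pi/3$. We have
$\re h\le0$ on the right side of the half-strip. The same holds on $(0,u]$, because
$h'\ge0$ there. By \eqref{inf}, $\re h$ is bounded above near infinity. By the
Phragm\'en--Lindel\"of principle, $\Omega$ therefore has a boundary point $z_0$, on
the left side or in $[x_0,0]$, at which $\re h$ has a positive upper limit from
within $\Omega$.

We claim that a path in $\Omega$ towards $z_0$ can be continued, with $\re h>0$, to a
point of $[x_0,0)$ other than $-\al$. If $z_0$ is on the left side, we follow that
side down to $x_0$. If $z_0\in(x_0,0)$, then $\re h>0$ in a punctured neighbourhood
of $z_0$. If $z_0=0$, then $\al=0$, since otherwise $\re h\to-\infty$ at $0$. In this
case $h(z)+1/z+v\log z$ is holomorphic near $0$ and real on the real axis. So, for
small $s$,
\[
\partial_\phi\re h(se^{\ii\phi})=(s^{-1}+O(s))\sin\phi\ge0,\qquad 0\le\phi\le\pi,
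\]
and we can follow a small circular arc to the negative axis. This proves the claim.
The resulting path from $u$ and its mirror image form $\mathcal C$.

For the second part, observe that $\partial_x\re h=\re h'<0$ near $u$ in the sector
$\pi/3\le\arg(z-u)\le\pi/2$. Since $\re h(u+\ii y)\le0$, this deals with a fixed
neighbourhood of $u$. If $v>0$, then $\re h(u+\ii y)$ is analytic, non-increasing and
tends to $-\infty$, so it is strictly negative for $y>0$. The result then follows
from \eqref{inf} and compactness. If $v=0$, then $F'(z)$ is the mean of $\ell''$ over
the segment $[z,z+\al]$. By \eqref{poles}, $\re h'(u+\ii y)<0$ for $y>0$, and
$\re h'\to-F'(u)<0$ at infinity in a vertical strip. So, for small $\delta$, we have
$\re h'<0$ throughout the region between the line $\re z=u$ and $\mathcal D$.
\hfill$\Box$

\medskip
It remains to compare the partition function with the eigenvalues. For a rectangle
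$R$ with at least as many columns as rows, let $T(R)$ be the sum of the eigenvalues
in Theorem \ref{tlaw}, computed from the angles in $R$.

\begin{lem}\label{lcomp}
Let $3\le k\le n$ and $m=\lceil1/\al\rceil$. Put $R=[1,k]\times[1,n]$ and
$R^+=[1-m,k+m]\times[1-m,n+m]$. There are random variables $B,B'\in(0,1]$ such that
\[
T(R)\le Z(k,n)^2\le4\,T(R^+)/(BB')^2,
\]
and $P(B<\ep)=P(B'<\ep)\le\ep$ for $0<\ep<1$.
\end{lem}
\textbf{Proof.} Let $Z_{li}$ be the weight of the paths which enter column $1$ along
row $l$ and leave column $n$ along row $i$. Taking the trace of $JH$ in \eqref{defH}
gives
\begin{equation}\label{trace}
T([i_1,i_2]\times[1,n])=\sum_{i_1\le l\le i\le i_2}(-1)^{(i_2-i)+(l-i_1)}Z_{li}^2 .
\end{equation}
Sum this over the four rectangles $R'$ with $i_1\in\{1,2\}$ and $i_2\in\{k-1,k\}$.
All terms cancel except $Z_{1k}^2$, so $Z(k,n)^2=\sum_{R'}T(R')$. Each $T(R')$ is
positive, and the lower bound follows.

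Let $B=\min(1,\max_{1\le d\le m}\sinh\theta_{k+d,n+d})$, and define $B'$ in the same
way from the angles $\theta_{1-d,1-d}$. By \eqref{grow}, moving the north-east corner
of a rectangle by $(1,1)$ does not decrease $T$. Moving it north by one step
multiplies $T$ by at least $\sinh^2\theta$, where $\theta$ is the angle at the new
corner. So the corner of each $R'$ can be brought to $(k+m,n+m)$ at the cost of a
factor $B^2$. Formula \eqref{trace} is invariant under a half-turn of the rectangle,
so the same argument applies at the south-west corner. Thus
$T(R^+)\ge(BB')^2T(R')$, which gives the upper bound.

Finally, $c(\al)\ge\int_0^\infty s^{\al-1}(1+s)^{-1}ds=\pi/\sin\pi\al\ge1/\al$. Hence
$\lambda_\al((0,\ep))\le\ep^\al$, and $P(B<\ep)\le\ep^{\al m}\le\ep$.
\hfill$\Box$

\medskip\noindent
\textbf{Proof of Theorem \ref{tmain}.} Put $\sigma=\chi t^{1/3}$, and take
$\zeta=\exp(-tf-\sigma r)$ in Theorem \ref{tdet}. Then
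\[
G(w)/G(z)=\exp\{th(w)-th(z)-\sigma r(w-z)\}.
\]
Choose the contours of Lemma \ref{lcont} for the limiting values of $(\al,v)$, with
$\delta$ so small that $u+\delta<1-\al$ and $u+\delta-x_0<1$. Translate them
horizontally so that they pass through the current critical point $u$; this
translation tends to zero along the sequence. There is $\kappa>0$ such that,
eventually,
\begin{equation}\label{cubic}
\re h(z)\ge\kappa|z-u|^3\ \text{ on }\mathcal C,\qquad
\re h(w)\le-\kappa\min(|w-u|^3,1)\ \text{ on }\mathcal D .
\end{equation}
Near $u$ this follows from Taylor's theorem, and on compact sets away from $u$ from
uniform convergence. Near infinity it follows from \eqref{inf}. When the limit of
$v$ is zero, we use here that $v\ge0$, and that in the limit $u=(1-\al)/2$, $F(u)=0$
and $F'(u)>0$.

Replace the part of $\mathcal D$ with $\re w<u+1/\sigma$ by a vertical segment. In the
Fredholm series we may shrink the circle, move the line to $\mathcal D$, and then
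deform the circle to $\mathcal C$. We can keep $0<\re(w-z)<1$, $0<\re w<1-\al$ and
$z\ne0$ throughout, so no pole is crossed. On the new contours
\[
|w-z'|\ge1/\sigma,\qquad |\sin\pi(z-w)|^{-1}=O(\sigma e^{-|\im w|}).
\]
Substitute $z=u+\tilde z/\sigma$ and $w=u+\tilde w/\sigma$. By \eqref{cubic}, and
because $\re\tilde w\le\min(|\tilde w|,\sigma)$, the rescaled kernel $\sigma^{-1}L$ is
$O(\exp(-\kappa'|\tilde z|^3))$ for some $\kappa'>0$, uniformly along the sequence.
The same bounds show that it converges pointwise to
\[
L_\infty(\tilde z,\tilde z')=\frac1{2\pi\ii}\int_{\infty e^{-\ii\pi/3}}^{\infty e^{\ii\pi/3}}
\frac{e^{\tilde w^3/3-r\tilde w}}{e^{\tilde z^3/3-r\tilde z}}\,
\frac{d\tilde w}{(\tilde z-\tilde w)(\tilde w-\tilde z')},
\]
where $\tilde z$ and $\tilde z'$ lie on the rays at angles $\pm2\pi/3$, oriented
upwards. Hadamard's inequality and dominated convergence give
$\det(I+L)\to\det(I+L_\infty)$. The limit is $\FG(r)$, as in \cite{BCF,BCR}: writing
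$(\tilde w-\tilde z)^{-1}=\int_0^\infty e^{-s(\tilde w-\tilde z)}ds$ and interchanging
the two factors turns $L_\infty$ into minus the Airy kernel on $L^2(r,\infty)$.

Now
\[
e^{-\zeta^2T(R)/2}\le\prod_a(1+\zeta^2x_a^2)^{-1/2}\le(1+\zeta^2T(R))^{-1/2}.
\]
Since $\sigma\to\infty$ and $\FG$ is continuous, we conclude that
$(\frac12\log T(R)-tf)/\sigma$ converges in law to $\FG$.

This conclusion also applies to $R^+$. Passing from $R$ to $R^+$ adds
$2m(\ell'(\al+u)-\ell'(u))$ to the expression $n\ell'(\al+u)-k\ell'(u)$, whose minimum
over $u$ is $tf$. The added term is $O(m\al)=O(1)$ at both minimisers. So the centring
changes by $O(1)$, while $\sigma$ changes by a factor $1+o(1)$. The theorem follows
from Lemma \ref{lcomp}.
\hfill$\Box$

\section{The symmetric polymer in continuous time}
\label{cts}

For $\al=0$ the free energy is
\[
f(0,v)=\inf_{0<u<1}[\ell''(u)+v\ell'(u)].
\]

\begin{thm}\label{tcts}
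The partition functions $\mathcal Z_t(y)$ are almost surely finite. If $t\to\infty$
and $y/t\to v\in\rr$, then
\[
P\left(\frac{\log\mathcal Z_t(y)-tf(0,|y|/t)}{\chi(0,|v|)\,t^{1/3}}\le r\right)\to\FG(r).
\]
Moreover, \eqref{cat} holds almost surely.
\end{thm}
\textbf{Proof.} Regard the lattice vertex $(i,j)$ as an event at time
$\al(i+j-1)/2$ on the bond $\{j-i,j-i+1\}$ of $\zz$. Its west and north edges
correspond to the site $j-i$, and its south and east edges to the site $j-i+1$.
Turning then means staying at a site, and going straight means crossing the bond.
Each bond receives an independent angle once in every period of length $\al$. For
fixed $t>0$ and $y\ge1$, put $k=\lfloor t/\al\rfloor$ and $n=k+y-1$. We claim that
\begin{equation}\label{approx}
Z(k,n)\to\mathcal Z_t(y)\quad\text{in law as }\al\to0 .
\end{equation}

First confine the paths to $[-M,M]$. The partition function is then an entry of an
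ordered product of matrices $e^{\theta S}$ with $\|S\|\le1$. Since $\al c(\al)\to1$,
the events with angles greater than $\ep$ converge in law to the corresponding points
of the Poisson processes. The sum $A_\ep$ of the remaining angles has mean $O(\ep)$,
uniformly in small $\al$. Deleting them changes the product by at most $A_\ep e^{A}$,
where $A$ is the sum of all the angles involved, and $A$ is tight. So the confined
partition functions converge.

We next bound the weight $w_M$ of the paths which leave $[-M,M]$. The bound will hold
both in continuous time and on the lattice for small $\al$. Expanding $\cosh$ and
$\sinh$, we may let a path cross a bond $p\ge0$ times at a single event, with weight
$\theta^p/p!$. Cut $[0,t]$ into $N$ equal intervals, and let $A_e$ be the sum of the
angles on the bond $e$ in one of them. During that interval, a given sequence of sites
which crosses each bond $e$ exactly $p_e$ times has total weight at most
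$\prod_eA_e^{p_e}/p_e!$. There are at most $2^{\sum p_e}$ such sequences from a given
starting point. So the paths from that point whose set of crossed bonds is $I$ have
weight at most $\prod_{e\in I}(e^{2A_e}-1)$.

For $\al\le1/4$ we have $\int(e^{\theta/2}-1)\nu_\al(d\theta)=O(\al)$, and
$\int(e^{\theta/2}-1)\,d\theta/\sinh\theta$ is finite. Thus
$E(e^{A_e/2}-1)=O(t/N)$ when $\al\le t/N\le1$. By Jensen's inequality we can fix $N$ so
that $E(e^{2A_e}-1)^{1/8}\le1/2$ for all small $\al$ and in continuous time. Summing
over the range and the endpoint of the path in each interval, and using independence,
\[
Ew_M^{1/8}\le\sum_{m_1+\cdots+m_N>M}\ \prod_{s=1}^N(m_s+1)^2\,2^{-m_s}.
\]
This tends to $0$ as $M\to\infty$, which proves \eqref{approx}. The same sum without
the restriction shows that $E\mathcal Z_t(y)^{1/8}<\infty$ for every $y$.

Now take a sequence of pairs $(t,y)$ as in the statement, with $y\ge1$. Note that
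$\mathcal Z_t(y)>0$ almost surely. By \eqref{approx} we can let $\al\to0$ along the
sequence so quickly that the L\'evy distance between the laws of $\log Z(k,n)$ and
$\log\mathcal Z_t(y)$ tends to zero, and that the centring in Theorem \ref{tmain} is
\[
tf(0,(y-1)/t)+o(1)=tf(0,y/t)+O(1).
\]
Theorem \ref{tmain} then gives the result. The case $y\le-1$ follows by reflection.
For $y=0$, concatenation of paths gives
$Y\mathcal Z_{t-1}(1)\le\mathcal Z_t(0)\le\mathcal Z_{t+1}(1)/Y'$, where $Y$ and $Y'$
have the law of $\mathcal Z_1(1)$, and the result follows again.

Finally, $\log\mathcal Z_t(0)$ is non-negative, integrable, non-decreasing in $t$, and
superadditive under time shifts. By Kingman's theorem $t^{-1}\log\mathcal Z_t(0)$
converges almost surely. The limit must be
$f(0,0)=\ell''(\frac12)=8\sum_{m\ge0}(4m+1)^{-2}$, which is the right side of
\eqref{cat}.
\hfill$\Box$

\section{Connection with random matrices and the Calogero--Moser system}
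\label{rmt}

Take $n=k$, $a_i=0$ and $b_j=\al$ in Theorem \ref{tlaw}. By Lemma \ref{lsph}, the
eigenvalues of $JH(k,k)$ have the same law as those of a real positive definite matrix
$X$ with Lebesgue density proportional to
\[
\varphi_0(X)^2\,(\det X)^{(\al-k-1)/2}\,\det(I+X)^{-1/2}.
\]
The largest eigenvalue lies between $k^{-1}\tr X$ and $\tr X$. So, for fixed $\al$, the
proof of Theorem \ref{tmain} shows that its logarithm has GUE Tracy--Widom
fluctuations, although the ensemble is orthogonally invariant.

There is also a statement about the whole process. Suppose the angles have laws
$\nu_{a_i+b_j}$. Multiply \eqref{jac} by \eqref{type} as before, but integrate out only
the points $x(i,n)$ with $i<k$. Comparing the results for $n$ and $n+1$ shows that
$(x(k,n))_{n\ge k}$ is a Markov chain in its own filtration, with transition kernel
\[
\prod_{i=1}^kc(a_i+b_{n+1})^{-1}\,\frac{\varphi_a(y)}{\varphi_a(x)}
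\Big(\frac{|y|}{|x|}\Big)^{b_{n+1}-\frac{k+1}2}K(x,y)\,\Delta(y)\,dy .
\]
In logarithmic coordinates this is a Doob transform of the Baxter operator of the
hyperbolic Calogero--Moser system \cite{H}, at coupling $1/2$. That system thus plays
the part for the polymer \eqref{zed} which the quantum Toda lattice plays for the
Brownian polymer \cite{O}.

\begin{thebibliography}{99}

\bibitem{ACQ}
G.~Amir, I.~Corwin and J.~Quastel.
Probability distribution of the free energy of the continuum directed random polymer
in $1+1$ dimensions.
{\em Comm. Pure Appl. Math.}, 64:466--537, 2011.

\bibitem{BaC}
G.~Barraquand and I.~Corwin.
Random-walk in Beta-distributed random environment.
{\em Probab. Theory Related Fields}, 167:1057--1116, 2017.

\bibitem{BCD}
G.~Barraquand, I.~Corwin and E.~Dimitrov.
Fluctuations of the log-gamma polymer free energy with general parameters and slopes.
{\em Probab. Theory Related Fields}, 181:113--195, 2021.

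\bibitem{BC}
A.~Borodin and I.~Corwin.
Macdonald processes.
{\em Probab. Theory Related Fields}, 158:225--400, 2014.

\bibitem{BCF}
A.~Borodin, I.~Corwin and P.~Ferrari.
Free energy fluctuations for directed polymers in random media in $1+1$ dimension.
{\em Comm. Pure Appl. Math.}, 67:1129--1214, 2014.

\bibitem{BCR}
A.~Borodin, I.~Corwin and D.~Remenik.
Log-gamma polymer free energy fluctuations via a Fredholm determinant identity.
{\em Comm. Math. Phys.}, 324:215--232, 2013.

\bibitem{BG}
A.~Borodin and V.~Gorin.
General $\beta$-Jacobi corners process and the Gaussian free field.
{\em Comm. Pure Appl. Math.}, 68:1774--1844, 2015.

\bibitem{CN}
H.~Chaumont and C.~Noack.
Characterizing stationary $1+1$ dimensional lattice polymer models.
{\em Electron. J. Probab.}, 23, 2018.

\bibitem{CDI}
D.~Chicherin, S.~Derkachov and A.~P. Isaev.
The spinorial $R$-matrix.
{\em J. Phys. A}, 46:485201, 2013.

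\bibitem{COSZ}
I.~Corwin, N.~O'Connell, T.~Sepp\"al\"ainen and N.~Zygouras.
Tropical combinatorics and Whittaker functions.
{\em Duke Math. J.}, 163:513--563, 2014.

\bibitem{CSS}
I.~Corwin, T.~Sepp\"al\"ainen and H.~Shen.
The strict-weak lattice polymer.
{\em J. Stat. Phys.}, 160:1027--1053, 2015.

\bibitem{FK}
J.~Faraut and A.~Kor\'anyi.
{\em Analysis on symmetric cones}.
Oxford University Press, 1994.

\bibitem{F}
S.~Fomin.
Schur operators and Knuth correspondences.
{\em J. Combin. Theory Ser. A}, 72:277--292, 1995.

\bibitem{H}
M.~Halln\"as.
Baxter $Q$-operator for the hyperbolic Calogero--Moser system.
arXiv:2311.03946.

\bibitem{HR}
M.~Halln\"as and S.~Ruijsenaars.
A recursive construction of joint eigenfunctions for the hyperbolic nonrelativistic
Calogero--Moser Hamiltonians.
{\em Int. Math. Res. Not.}, 2015. arXiv:1305.4759.

\bibitem{He}
S.~Helgason.
{\em Groups and geometric analysis}.
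Academic Press, 1984.

\bibitem{KKS}
R.~M. Kashaev, I.~G. Korepanov and S.~M. Sergeev.
Functional tetrahedron equation.
{\em Theoret. and Math. Phys.}, 117, 1998. arXiv:solv-int/9801015.

\bibitem{KN}
M.~G. Krein and A.~A. Nudel'man.
{\em The Markov moment problem and extremal problems}.
American Mathematical Society, 1977.

\bibitem{MO}
J.~Moriarty and N.~O'Connell.
On the free energy of a directed polymer in a Brownian environment.
{\em Markov Process. Related Fields}, 13:251--266, 2007.

\bibitem{O}
N.~O'Connell.
Directed polymers and the quantum Toda lattice.
{\em Ann. Probab.}, 40:437--458, 2012.

\bibitem{OO}
N.~O'Connell and J.~Ortmann.
Tracy--Widom asymptotics for a random polymer model with gamma-distributed weights.
{\em Electron. J. Probab.}, 20, 2015.

\bibitem{OSZ}
N.~O'Connell, T.~Sepp\"al\"ainen and N.~Zygouras.
Geometric RSK correspondence, Whittaker functions and symmetrized random polymers.
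{\em Invent. Math.}, 197:361--416, 2014.

\bibitem{OY}
N.~O'Connell and M.~Yor.
Brownian analogues of Burke's theorem.
{\em Stochastic Process. Appl.}, 96:285--304, 2001.

\bibitem{S}
T.~Sepp\"al\"ainen.
Scaling for a one-dimensional directed polymer with boundary conditions.
{\em Ann. Probab.}, 40:19--73, 2012.

\bibitem{TL}
T.~Thiery and P.~Le Doussal.
On integrable directed polymer models on the square lattice.
{\em J. Phys. A}, 48:465001, 2015.

\end{thebibliography}
\end{document}
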